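\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mN}{{\mathbb N}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mL}{{\mathbb L}}
\newcommand{\mI}{{\mathbb I}}
\newcommand{\cD}{{\mathscr D}}
\newcommand{\cE}{{\mathscr E}}
\newcommand{\cK}{{\mathscr K}}
\newcommand{\cQ}{{\mathscr Q}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\cX}{{\mathscr X}}
\newcommand{\cY}{{\mathscr Y}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\fO}{{\mathfrak O}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sC}{{\mathsf C}}
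\newcommand{\sE}{{\mathsf E}}
\newcommand{\oG}{\overline{G}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\rH}{{\rm H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coind}{Coind}

\begin{document}

\title[Galois groups at a normal crossing]
{Galois groups at a normal crossing in characteristic $p>0$\\
Undecidability of Abhyankar's local problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. Abhyankar asked which finite groups are Galois groups of \'etale covers of $k[[x_1,\dots,x_n]][1/x_1\cdots x_t]$. His conjectural answer is correct for $t=1$ and incorrect for $t\geq 2$. We prove that, for any fixed $k$ and $n\geq t\geq 26$, no algorithm recognizes these groups. Thus the conjecture cannot be repaired by any condition that can be tested on the multiplication table.
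\end{abstract}

\keywords{Local fundamental group, wild ramification, Abhyankar's conjectures, embedding problems, Hilbert's tenth problem.}
\subjclass[2020]{primary 14F35, secondary 12F12, 14G17, 11U05}

\maketitle

\section{Introduction}

This article concerns Abhyankar's problem of describing the Galois groups of the covers of a regular local scheme that are branched along a divisor with normal crossings. Let $k$ be an algebraically closed field, $n\geq 2$, $1\leq t\leq n$, and let $\pi_A(X)$ be the set of finite quotients of the fundamental group of
\[
X=\Spec\, k[[x_1,\dots,x_n]][1/x_1\cdots x_t].
\]
In characteristic $0$, it consists of the abelian groups with $t$ generators. In characteristic $p>0$, Abhyankar found that it contains non-solvable groups \cite{ab1}. This led him to his conjecture on affine curves, proved by Raynaud \cite{ray} and Harbater \cite{har}, and later to his {\em local conjecture} \cite{ab2}: a finite group $G$ should belong to $\pi_A(X)$ if and only if $G/p(G)$ is abelian with $t$ generators, where $p(G)$ is the subgroup generated by the $p$-subgroups. Harbater and Stevenson proved it for $t=1$ \cite{hs}. Harbater and van der Put disproved it for $t\geq 2$ \cite{hp}. They showed, by means of valuations of higher rank, that $p(G)$ must have an abelian supplement in $G$, which is not automatic. The determination of $\pi_A(X)$ for $t\geq 2$ has remained open; we refer to \cite{hops} for its history.

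Our main result is that, for $t\geq 26$, the problem has no answer of the expected kind: {\em there is no algorithm which decides whether a given finite group belongs to $\pi_A(X)$} \eqref{main}. Here the field $k$ of characteristic $p>0$ and the integers $n$ and $t$ are fixed, and the input is the multiplication table of the group. We have not tried to lower the bound on $t$. The cases $2\leq t\leq 25$, and the global problem for complements of hyperplanes in projective space, are not settled here.

We reduce Hilbert's tenth problem to the problem above. Fix a suitable prime $\ell\neq p$. A Galois cover of $X$ with group $G$ determines, at each monomial valuation, a homomorphism $\mZ_\ell^n\rightarrow G$ up to conjugation. Harbater and van der Put use inertia at such valuations to produce abelian supplements. We study how it varies with the valuation. For suitable groups $G$, this variation defines continuous maps from a polyhedron of valuations to finite graphs, and hence homotopy classes of paths. Although $G$ is finite, there are infinitely many such classes. We choose $G$ so that they must satisfy a prescribed system of equations. As in the work of B\"uchi and Senger \cite{bs} and of Ciobanu and Garreta \cite{cg}, commutation and the counting of letters suffice to express multiplication. Undecidability arising from continuous maps between finite complexes occurs, in another context, in \cite{gk}.

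Conversely, we have to construct a cover from a solution. The group $G$ is an extension of a direct product of simple pieces. We write down a torsor under this product and show that it lifts. The obstructions are cup products. They vanish by the argument of Lusternik and Schnirelmann, applied to the adic space of $X$ for the $(x_1\cdots x_t)$-adic topology. Almost all of them have degree two. Those of degree three come from a single universal situation, and we remove them by Achinger's theorem \cite{ach}.

There are two parts. The first constructs torsors over Tate rings and proves the lifting results. The second treats the scheme $X$. Monomial valuations are studied in Section \ref{val}, and equations between paths in Section \ref{eqs}. The groups are defined and the main results stated in Section \ref{state}; the proofs occupy Sections \ref{Pnec} and \ref{Psuf}.

\part{Torsors over Tate rings}

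\section{Two covers of the line and their inverse images}

\subsection{}\label{not0}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $t\geq 26$ is an integer, and $\ell>t$ is a prime with $\ell\equiv 1 \bmod p$. We fix an isomorphism $\mQ_\ell/\mZ_\ell\simeq \mu_{\ell^\infty}(k)$ and put $A=\mF_\ell^t$. The Kummer $\mF_\ell$-torsor of a unit $f$ is denoted by $[f]$. A torsor {\em reduces} to a subgroup if it is induced from a torsor under that subgroup. We shall use several times that an $\mF_\ell$-vector space is not a union of at most $\ell$ proper subspaces.

\begin{lem}\label{covers}
{\rm (i)}\ There are a finite group $Q$, with no element of order $\ell^2$, and a $Q$-torsor $\cQ$ over $k[T]$ with the following property. Over $k((1/T))$, it reduces to a subgroup $Q_\infty$ which is an extension of $\mF_\ell$ by $\mZ/p$, and the associated $\mF_\ell$-torsor is $[T]$.

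{\rm (ii)}\ There is a torsor $\cQ'$ over $k[T^{\pm1}]$ under the non-abelian group $Q'=\mF_\ell\rtimes \mZ/p$, whose associated $\mZ/p$-torsor is $Y^p-Y=T$. It reduces to the $\mF_\ell$-torsor $[T]$ over $k((T))$, and to $\mZ/p$ over $k((1/T))$.
\end{lem}

(i) The curve $Y^p-Y=T^{p+1}$ has positive genus and one point at infinity. The maximal pro-$\ell$ quotient of its fundamental group is free on generators $a_i,b_i$, and $\prod[a_i,b_i]$ generates inertia at infinity (\cite{sga1} XIII 2.12). This element has order $\ell$ in the largest quotient of exponent $\ell$ and class at most $2$. That quotient is characteristic, so the corresponding cover is Galois over the $T$-line. Its inertia group at infinity has order $p\ell$, whence the assertion.

(ii) Let $\zeta\in\mF_\ell^\times$ have order $p$. On the curve $Y^p-Y=T\neq 0$, consider the class $\sum_{a\in\mF_p}\zeta^a[Y-a]$. The translation $Y\mapsto Y+1$ multiplies it by $\zeta$, so it defines a Galois cover with group $Q'$. At the point $Y=0$ the class is $[T]$. At infinity it is trivial, because $\sum\zeta^a=0$.

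\subsection{}\label{tate}
Let $B_0$ be a noetherian $k$-algebra which is a domain, complete for the $\varpi$-adic topology defined by an element $\varpi\neq0$. Put $B=B_0[1/\varpi]$ and $\cX=\Spa(B,B^+)$, where $B^+$ is the integral closure of $B_0$ in $B$. For $f\in B$, let $v(f)\colon \cX\rightarrow (-\infty,+\infty]$ be the additive valuation of $f$ at the rank one generization of a point, normalized by $v(\varpi)=1$. This is a continuous function. We use the same notation on finite covers of $\cX$.

If $v(f)>0$ on an open subset $\Omega$, then $T\mapsto f$ defines a homomorphism $k[[T]]\rightarrow \co(\Omega)$, which extends to $k((T))$ if $f$ is invertible on $\Omega$. In particular $[1+f]$ is trivial on $\Omega$.

We suppose given units $x_1,\dots,x_t$ of $B$ with $0\leq v(x_i)\leq 1$. We denote by $\cK$ the $A$-torsor $([x_1],\dots,[x_t])$.

\begin{defi}\label{onoff}
Let $\cS$ be a torsor over $B$ under a finite group $S$, and let $\Omega\subset\cX$ be open. We say that $\cS$ is {\em off} over $\Omega$ if it reduces there to a subgroup of order prime to $\ell$. We say that it is {\em on} over $\Omega$ if $\cK\times\cS$ reduces there to a subgroup of $A\times S$ whose projection to $S$ is injective.
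\end{defi}

\subsection{}\label{qprime}
Let $g$ be a unit of $B$. For a non-zero $\lambda\in \mF_\ell^t$, represented in $\{0,\dots,\ell-1\}^t$, let $\cQ'_\lambda(g)$ be the inverse image of $\cQ'$ by $T\mapsto x^\lambda g^\ell$. For a basis $\fb$ of $\mF_\ell^t$, put $\cQ'_\fb(g)=\prod_{\lambda\in\fb}\cQ'_\lambda(g)$. For the standard basis we write $\cQ'(g)$.

By \ref{covers}(ii) and \ref{tate}, over $\{v(g)>0\}$ the torsor $\cK\times\cQ'_\fb(g)$ reduces to the graph of an isomorphism $A\simeq\mF_\ell^{\fb}$. Hence $\cQ'_\fb(g)$ {\em is on over $\{v(g)>0\}$}. Likewise $\cQ'(g)$ {\em is off over $\{v(g)<-1\}$}.

\subsection{}\label{step}
Let $h\in B$, and let $\beta\colon\mZ\rightarrow\{0,1\}$ be a function with finitely many {\em jumps}, that is, integers $r$ with $\beta(r-1)\neq\beta(r)$. For $1\leq i\leq t$, put
\begin{equation}\label{poly}
F_i(h)=\varpi^{-\ell}\,x_i^{\beta(+\infty)}\prod_{r\ {\rm jump}}
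\left(1+x_i^{\beta(r-1)-\beta(r)}(h/\varpi^r)^\ell\right).
\end{equation}
We denote by $\cQ(\beta,h)$ the $Q^t$-torsor $\prod_i F_i(h)^*\cQ$ over $B$.

\begin{lem}\label{step2}
Let $\mI$ be a non-empty open interval of $(-\infty,+\infty]$. Suppose that $\beta$ takes the same value $\delta$ at all integers at distance at most $2$ from $\mI$. Then, over $\{v(h)\in\mI\}$, the torsor $\cQ(\beta,h)$ is on if $\delta=1$ and off if $\delta=0$.
\end{lem}

Every jump $r$ is at distance $>1$ from $\mI$. If $r$ lies below $\mI$, its factor in \eqref{poly} has valuation $0$ and trivial Kummer class. If $r$ lies above $\mI$, its factor has negative valuation and Kummer class $(\beta(r-1)-\beta(r))[x_i]$. Thus $v(F_i(h))<0$ and $[F_i(h)]=\delta[x_i]$. By \ref{covers}(i), $\cQ(\beta,h)$ reduces to a $Q_\infty^t$-torsor whose associated $A$-torsor is $\delta\cK$. If $\delta=0$, it reduces further to $(\mZ/p)^t$. If $\delta=1$, then $\cK\times\cQ(\beta,h)$ reduces to the graph of $Q_\infty^t\rightarrow A$.

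\begin{lem}\label{close}
There is an integer $\nu\geq0$, depending only on $\cQ$, with the following property. Let $F,F'\in B$ and $N\geq0$. If $v(F)\geq -N$, $v(F')\geq -N$ and $v(F-F')>\nu N$ on an open subset $\Omega$, then $F^*\cQ\simeq F'^*\cQ$ over $\Omega$.
\end{lem}

This is an elementary case of the comparison of the two inverse images of a cover on a tubular neighbourhood, or dilatation, of the diagonal \cite{as1,as2}; here is a direct proof. Let $Z$ be the scheme of isomorphisms between the two inverse images of $\cQ$ on $\mA^2=\Spec k[T,T']$. It is finite \'etale of degree $q=|Q|$, and has the identity section over the diagonal. Let $\omega\in\co(Z)$ lift the idempotent of this section. Its characteristic polynomial has the form
\[
Y^{q-1}(Y-1)+(T-T')P(T,T',Y),\qquad \deg_YP<q.
\]
Let $\nu$ bound the degree of $P$ in $(T,T')$. Under the hypotheses, the coefficients of the second term have positive valuation on $\Omega$. So exactly one point of each geometric fibre of $(F,F')^*Z$ over $\Omega$ satisfies $v(\omega-1)>0$. These points form an open subspace, which is therefore a section.

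\section{Clauses and lifting}

\subsection{}\label{clause}
Let $G$ be a finite group with a homomorphism $\epsilon\colon G\rightarrow A$. We call {\em switch} a homomorphism from $G$ to a finite group. A {\em clause} is a pair $(I\,|\,J)$ of finite sets of switches, with $|J|<\ell$. An elementary abelian $\ell$-subgroup $D\subset G$ {\em violates} the clause if the switches of $I$ are trivial on $D$, while $\epsilon$ and the switches of $J$ are injective on $D$.

Let $\cY$ be a $G$-torsor over $B$ with $\epsilon_*\cY\simeq\cK$. We say that $\cY$ {\em satisfies} the clause over an open subset $\Omega\subset\cX$ if one of the following holds over $\Omega$:

(a)\ $S_*\cY$ is on for some $S\in I$;

(b)\ $S_*\cY$ is off for some $S\in J\cup\{\epsilon\}$;

(c)\ $S_*\cY\simeq S'_*\cY$ for some $S\in I$ and $S'\in J$ with the same target.

\noindent We say that $\cY$ satisfies the clause {\em in $m$ colours} if $\cX$ is the union of $m$ open subsets, each of which is a disjoint union of open subsets over which $\cY$ satisfies the clause.

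\subsection{}\label{class}
Let $D\simeq\mF_\ell^m$ be a subgroup of $G$, and choose a basis $\chi_1,\dots,\chi_m$ of $\Hom(D,\mF_\ell)$. We denote by
\[
e_D\in \rH^m(G,\Coind_D^G\mF_\ell)\simeq\rH^m(D,\mF_\ell)
\]
the class corresponding to $\chi_1\cup\dots\cup\chi_m$ under Shapiro's isomorphism. A homomorphism of finite groups $\tG\rightarrow G$ {\em imposes} a clause {\em in degree $m$} if the inverse image of $e_D$ on $\tG$ is zero for every subgroup $D\simeq\mF_\ell^m$ that violates the clause.

\begin{prop}\label{vanish}
Let $\varphi\colon\pi_1(\Spec B)\rightarrow G$ define a torsor $\cY$ which satisfies a clause in $m$ colours. Then $\varphi^*e_D=0$ for every subgroup $D\simeq\mF_\ell^m$ that violates the clause.
\end{prop}

We use two comparison theorems. For a connected affine $\mF_p$-scheme, the \'etale cohomology of a finite locally constant sheaf is the cohomology of the fundamental group (\cite{ach} 1.1.1). For a complete Tate ring with a noetherian ring of definition, the scheme and the affinoid adic space have the same \'etale cohomology with coefficients in $\mF_\ell$ (\cite{hub} 3.2.2). The sheaf defined by $\Coind_D^G\mF_\ell$ is the direct image of $\mF_\ell$ from $\cY/D$. So it suffices to show that the $D$-torsor $\cY\rightarrow\cY/D$ pulls $\chi_1\cup\dots\cup\chi_m$ back to zero on the adic space of $\cY/D$.

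Suppose that $\cY$ satisfies the clause over $\Omega$. Let $\psi\colon G\rightarrow G'$ be $(\epsilon,S)$, $S$ or $(S,S')$ in the cases (a), (b), (c) respectively. Then $\psi_*\cY$ reduces over $\Omega$ to a subgroup $G''$, given by \ref{onoff} in the first two cases and equal to the diagonal in the third. No non-trivial element of $D$ has its image conjugate into $G''$. Thus $\cY|_\Omega$ maps equivariantly to the finite set $G'/G''$, on which $D$ acts freely. The inverse image of a set of representatives of the $D$-orbits trivializes $\cY\rightarrow\cY/D$ above $\Omega$.

Consequently $\chi_j$ vanishes above the $j$-th colour, and comes from a class with supports in the complement. These $m$ closed sets have empty intersection, so the cup product is zero.

\begin{lem}\label{rank}
Suppose that $\tG\rightarrow G$ imposes $(I\,|\,J)$ in degree $m$. Let $\mZ_\ell^t\rightarrow\tG$ be a continuous homomorphism which induces a homomorphism $s\colon\mF_\ell^t\rightarrow G$ with $\epsilon\circ s$ bijective. For a switch $S$, let $d(S)$ be the codimension of $\ker(S\circ s)$. Then
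\begin{equation}\label{ineq}
\min_{S\in J\cup\{\epsilon\}}d(S)\ \leq\ \sum_{S\in I}d(S)+m-1 .
\end{equation}
\end{lem}

Suppose the contrary, and put $V=\bigcap_{S\in I}\ker(S\circ s)$. For $S\in J\cup\{\epsilon\}$, the subspace $V_S=V\cap\ker(S\circ s)$ has codimension at least $m$ in $V$. There are at most $\ell$ of these subspaces. So we can choose $v_1,\dots,v_m\in V$ successively, with $v_j\notin V_S+\langle v_1,\dots,v_{j-1}\rangle$ for all $S$. Then $D=s(\langle v_1,\dots,v_m\rangle)$ violates the clause. Lifting the $v_j$, we get a homomorphism $\mZ_\ell^m\rightarrow\tG$ whose image in $G$ is $D$. It kills $e_D$, and hence also $\chi_1\cup\dots\cup\chi_m$, which is the image of $e_D|D$ by the adjunction map $\Coind_D^G\mF_\ell\rightarrow\mF_\ell$. But this product generates $\rH^m(\mZ_\ell^m,\mF_\ell)\neq0$.

\section{A norm form}

\subsection{}\label{norm}
In this section we take
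\[
B_0=k[[x_1,\dots,x_t,y,Z_1,Z_2]],\qquad \varpi=x_1\cdots x_t\,y .
\]
Put $d=\ell^t$ and $K=d(t+10)+3$. On $\cK$, consider the function $\phi=\sum_{i=1}^t\varpi^ix_i^{1/\ell}$, and put
\[
H(Z_1,Z_2)=\prod_{g\in A}(Z_1-g(\phi)Z_2).
\]
This is a form of degree $d$ with coefficients in $k[x_1,\dots,x_t,y]$, and $H(Z_1,0)=Z_1^d$.

Let $\beta_m$ be the characteristic function of the integers $\leq m$. Put $G_0=A\times(Q^t)^3$, with projections $\epsilon,\kappa_0,\kappa_1,\kappa_2$, and consider the $G_0$-torsor
\[
\cY_0=\cK\times\cQ(\beta_K,H)\times\cQ(\beta_3,Z_1)\times\cQ(\beta_3,Z_2).
\]
By \ref{step2}, $\cQ(\beta_m,h)$ is on over $\{v(h)<m-2\}$ and off over $\{v(h)>m+3\}$.

\begin{prop}\label{Pi}
There is a homomorphism of finite groups $\Pi\rightarrow G_0$ which imposes the clauses $(\kappa_0\,|\,\kappa_1)$ and $(\kappa_0\,|\,\kappa_2)$ in degree $3$, and such that $\cY_0$ is induced from a $\Pi$-torsor over $B$.
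\end{prop}

Let $j\in\{1,2\}$. The space $\cX$ is covered by $\{v(Z_j)>6\}$, where $\kappa_{j*}\cY_0$ is off, by $\{v(H)<K-2\}$, where $\kappa_{0*}\cY_0$ is on, and by
\[
\Omega=\{v(Z_j)<7,\ v(H)>d(t+10)\}.
\]
We show that $\cK$ is trivial over $\Omega$. The $i$-th term of $\phi$ has valuation in $[i,i+1/\ell]$. Hence $1\leq v(g\phi)\leq2$, and $v(g\phi-g'\phi)<t+1$ for $g\neq g'$. At a point of $\cK$ above $\Omega$, some factor $Z_1-g(\phi)Z_2$ has valuation $>t+10$. One of its two terms has valuation $<9$, so they have the same valuation. Therefore $v(Z_2)\leq v(Z_1)$, and $v(Z_2)<7$. Two distinct factors then differ by an element of valuation $<t+8$, so $g$ is unique. It follows that $\{v(Z_1-\phi Z_2)>t+10\}$ is a section of $\cK$ over $\Omega$.

Thus $\cY_0$ satisfies both clauses in three colours. By \ref{vanish}, the finitely many classes $e_D$ concerned vanish on $\pi_1(\Spec B)$. We take for $\Pi$ a finite quotient of this group through which the homomorphism to $G_0$ factors, and on which these classes already vanish.

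\part{Galois groups at a normal crossing}

\section{Notation and conventions}

\subsection{}
We keep the notation of \ref{not0}, and fix once and for all the finite groups $Q$, $Q'$ and the homomorphism $\Pi\rightarrow G_0$. Let $n\geq t$. We put
\[
R=k[[x_1,\dots,x_n]],\qquad \pi=x_1\cdots x_t,\qquad X=\Spec R[1/\pi].
\]
Since $R$ is factorial and $R^\times$ is $\ell$-divisible, $[x_1],\dots,[x_t]$ is a basis of $\rH^1(X,\mF_\ell)$.

\subsection{}\label{orders}
Let $M=\mZ^n$ be the group of exponents and $\Lambda=\Hom(M,\mZ_\ell)=\mZ_\ell^n$. An element $\gamma\in\Lambda$ defines a character
\[
\chi_\gamma\colon M_\mQ/M\rightarrow\mQ_\ell/\mZ_\ell\subset k^\times.
\]
Let $\fO$ be the set of total orders on the group $M$ for which the basis vectors are positive. It is a compact space, the conditions $m\succ0$ being open and closed. By Dickson's lemma, the exponents of a non-zero element of $R[1/\pi]$ lie in the union of the sets $m+\mN^n$ for finitely many of these exponents $m$. So each $\prec$ in $\fO$ defines, by the least exponent, a valuation $v_\prec$ of the fraction field of $R$. Its value group is $M$, its residue field is $k$, and $v_\prec(f)$ is locally constant in $\prec$.

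For $w\in\mR_{>0}^n$, we say that $\prec$ {\em refines} $w$ if $m\succ0$ implies $\langle w,m\rangle\geq0$. Such orders exist. We put
\[
M_w=\{m\in M\mid\langle w,m\rangle=0\},\qquad \Lambda_w=\Hom(M/M_w,\mZ_\ell)\subset\Lambda .
\]
If $M_w=0$, a unique order refines $w$.

\section{Inertia at monomial valuations}\label{val}

\subsection{}\label{inertial}
Let $\varphi\colon\pi_1(X)\rightarrow G$ be a continuous homomorphism to a finite group, and $\mL$ the corresponding Galois extension of the fraction field of $R$. Let $y$ be an extension of $v_\prec$ to $\mL$, with value group $M_y\subset M_\mQ$. Its stabilizer $I_y$ is also its inertia group. The residues of the quotients $g(f)/f$ define a surjection
\[
I_y\rightarrow\Hom(M_y/M,k^\times)
\]
whose kernel is a $p$-group (\cite{ep} \S5.3). A homomorphism $\rho\colon\Lambda\rightarrow I_y$ is called {\em inertial} if it is continuous and the residue of $\rho(\gamma)(f)/f$ is $\chi_\gamma(y(f))$ for all $\gamma\in\Lambda$ and $f\in\mL^\times$.

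The image of an inertial homomorphism is a Sylow $\ell$-subgroup of $I_y$, and each Sylow $\ell$-subgroup is the image of exactly one. So we obtain a homomorphism $\rho_\prec\colon\Lambda\rightarrow G$, well defined up to conjugation and functorial in $G$.

\begin{prop}\label{cont}
{\rm (i)}\ The conjugacy class of $\rho_\prec$ is locally constant on $\fO$.

{\rm (ii)}\ If $\prec$ and $\prec'$ refine the same $w\in\mR_{>0}^n$, the restrictions of $\rho_\prec$ and $\rho_{\prec'}$ to $\Lambda_w$ are conjugate.
\end{prop}

(i) Give the spaces of valuations their constructible topology, which is compact and Hausdorff. The map $\prec\ \mapsto v_\prec$ is continuous and injective. So the valuations $y$ of \ref{inertial} form a compact space of which $\fO$ is a quotient, and we may argue near a given $y$. Choose $f_1,\dots,f_r\in\mL^\times$ whose values generate $M_y$. For $y'$ near $y$, we have $I_{y'}\subset I_y$, because the Galois group acts continuously. We also have $y'(f_j)=y(f_j)$, because the equality $y(f_j)=m/N$ says that $f_j^N/x^m$ is a unit. Finally, for $g\in I_y$, the residues of $g(f_j)/f_j$ at $y$ and at $y'$ are the same element of $k$. Hence a homomorphism inertial at $y'$ is inertial at $y$.

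(ii) The composite $y_w=w\circ y$ is a real valuation of $\mL$, whose restriction to $R$ depends only on $w$. Its inertia group is contained in $I_y$, and has tame quotient $\Hom(wM_y/wM,k^\times)$, by the same pairing. Choose a Sylow $\ell$-subgroup $S$ of this inertia group, and an inertial $\rho$ whose image contains $S$. For $\gamma\in\Lambda_w$, the value $\chi_\gamma(y(f))$ depends only on $y_w(f)$. So $\chi_\gamma$ corresponds to a unique element of $S$, and this element is $\rho(\gamma)$. Thus $\rho|\Lambda_w$ is determined by the pair $(y_w,S)$. All such pairs are conjugate.

\begin{prop}\label{convex}
Suppose that $G=Q'$, and let $\theta\in\rH^1(X,\mZ/p)$ be the class induced by $\varphi$.

{\rm (i)}\ If $\theta\neq0$, there are $i\leq t$ and $m\in M$ with $m_i<0$ such that $\rho_\prec$ is trivial whenever $m\prec0$.

{\rm (ii)}\ Let $w,w'\in\mR_{>0}^n$ with $M_w=M_{w'}=0$. Suppose that $\rho_\prec$ is non-trivial for the order refining $w$ and for the order refining $w'$. Then $\ker\rho_\prec$ is the same for all orders refining a point of the segment $[w,w']$.
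\end{prop}

Represent $\theta$ by an Artin--Schreier equation $Y^p-Y=f$. We may remove from $f$ the terms with exponent in $\mN^n$, and replace the sum of the terms with exponent in $pM$ by its $p$-th root. The exponents are bounded below, so after finitely many steps no exponent of $f$ lies in $\mN^n\cup pM$. If an exponent of $f$ is $\prec0$, then $\theta$ is ramified at $v_\prec$, so $I_y$ has a non-trivial normal $p$-subgroup. The subgroups of order $p$ of $Q'$ are their own normalizers, hence $\rho_\prec$ is trivial. This proves (i).

Under the hypotheses of (ii), both $w$ and $w'$ therefore lie in
\[
U=\{w''\in\mR_{>0}^n\mid \langle w'',m\rangle>0\ \text{for every exponent $m$ of $f$}\}.
\]
This is a convex cone, open by Dickson's lemma. Choose linearly independent $u_1,\dots,u_n\in U\cap\mZ^n$ which span a cone containing $[w,w']$ in its interior. Replacing $u_j$ by the sum of $\ell Nu_j$ and the $j$-th basis vector, with $N$ large, we may assume that their determinant is prime to $\ell$.

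The substitution $x^m\mapsto\prod_j(x'_j)^{\langle u_j,m\rangle}$ embeds $R$ in $R'=k[[x'_1,\dots,x'_n]]$ and sends $f$ into $R'$. Over $R'[1/x'_1\cdots x'_n]$, our torsor thus reduces to an $\mF_\ell$-torsor. This is the Kummer torsor of a monomial in the $x'_j$, and hence of $x^m$ for some $m\in M$. If $\prec$ refines a point of $[w,w']$, it extends to an order on the exponents of $R'$ for which the $x'_j$ are positive. The corresponding valuation extends $v_\prec$. Computing with it, we find that $\ker\rho_\prec=\{\gamma\mid\gamma(m)\equiv0\bmod\ell\}$.

\section{Equations between paths}\label{eqs}

\subsection{}\label{graphs}
We use four oriented graphs, each with an {\em origin} and a {\em terminus}.

The graph $\Gamma_1$ has one vertex and a loop $a$.

The graph $\Gamma_2$ has one vertex and two loops $a,b$.

The graph $\Gamma_3$ has an edge $a$ from the origin to a second vertex, and an edge $b$ back. Its terminus is its origin.

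The graph $\Gamma_4$ is a single edge $a$ from the origin to a distinct terminus.

\noindent We divide each edge in three. The graphs become simplicial complexes of dimension one with at most six vertices. The empty set counts as a simplex. A {\em projection} $\alpha\colon\Gamma_i\rightarrow\Gamma_1$ sends some of the edges $a,b$ onto the loop $a$ and contracts the others. It is a simplicial map. We write $\alpha_a$, $\alpha_b$ or $\alpha_{ab}$ according to the edges that are not contracted.

\begin{defi}\label{system}
A {\em system} $\cE$ consists of finitely many unknowns $U$, each with a graph $\Gamma_U$ from the list \ref{graphs}, and of finitely many equations of the forms
\[
\alpha(U)=V,\qquad W=UV .
\]
In the first, $\alpha\colon\Gamma_U\rightarrow\Gamma_V=\Gamma_1$ is a projection. In the second, the three unknowns have the same graph, $\Gamma_1$ or $\Gamma_2$. We assume that every unknown occurs in an equation. A {\em solution} assigns to each $U$ a homotopy class of paths from the origin to the terminus of $\Gamma_U$, so that the equations hold.
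\end{defi}

\subsection{}\label{timed}
A {\em timed path} is a sequence, indexed by $\mZ$, of letters $a,b$ and blanks, with finitely many letters, which read in order form an oriented path from the origin to the terminus. Projections act on timed paths term by term, a contracted edge becoming a blank.

A {\em timed solution} of $\cE$ assigns a timed path to each unknown, so that each equation holds in the following sense after the paths occurring in it have been translated, independently of one another. For $\alpha(U)=V$, the two sequences are equal. For $W=UV$, the sequence $U$ is blank at the times $j\geq0$, the sequence $V$ is blank at the times $j<0$, and $W$ agrees with $U$ for $j<0$ and with $V$ for $j\geq0$.

\begin{prop}\label{dioph}
There is an algorithm which associates with each polynomial $P$ with integer coefficients a system $\cE_P$ having the following properties. If $P$ has an integer zero, then $\cE_P$ has a timed solution. If $\cE_P$ has a solution, then $P$ has an integer zero.
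\end{prop}

Replace each variable of $P$ by a difference of two variables, and write the resulting equation as $P_+=P_-$, with non-negative coefficients and positive constant terms. Introduce an unknown for each intermediate sum and product. With $q(x)=x(x+1)$, the relation $z=xy$ is equivalent to $q(x+y)=q(x)+q(y)+z+z$. We obtain a set $\cD$ of equations of the forms
\[
x=1,\qquad z=x+y,\qquad z=x(x+1).
\]
An integer solution of $\cD$ gives a zero of $P$, and a zero of $P$ gives a solution of $\cD$ in positive integers. We may assume that $\cD$ has an unknown defined to be $1$, and an unknown $x'$ defined to be $x+1$ for each equation of the third form.

For each unknown $x$ of $\cD$, take an unknown $\langle x\rangle$ with graph $\Gamma_1$. Its value $a^x$ represents the integer $x$. Given a positive solution of $\cD$, we assign to it the timed path made of $x$ consecutive letters. We express $x=1$ by $\alpha_a(E)=\langle x\rangle$, with $\Gamma_E=\Gamma_4$, and $z=x+y$ by $\langle z\rangle=\langle x\rangle\langle y\rangle$.

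To express $z=x(x+1)$, we first take new unknowns $U,V,W$ with graph $\Gamma_2$ and $Y$ with graph $\Gamma_1$, and the equations
\begin{equation}\label{div}
\begin{gathered}
W=UV,\qquad W=VU,\\
\alpha_{ab}(U)=\langle x\rangle,\quad \alpha_b(U)=\langle 1\rangle,\quad
\alpha_{ab}(W)=\langle z\rangle,\quad \alpha_b(W)=Y.
\end{gathered}
\end{equation}
In a solution, $U$ and $W$ commute in a free group, so they are powers of one element. Writing $Y=a^y$, we get $z=xy$. Conversely, if $z=xy$ with $x,y\geq1$, the words $U=ba^{x-1}$, $V=U^{y-1}$, $W=U^y$, written without interior blanks, give a timed solution of \eqref{div}. In it, $Y$ has $y$ letters at intervals of length $x$.

We add a second copy of \eqref{div}, with new unknowns and with $x',Y'$ in place of $x,Y$. Finally we add
\[
Y=\langle 1\rangle Y'',\qquad\alpha_a(C)=Y'',\qquad\alpha_b(C)=Y',\qquad\text{where }\Gamma_C=\Gamma_3 .
\]
If $Y'=a^{y'}$, these equations give $y=y'+1$. Then $z=x(y'+1)=(x+1)y'$, so $z=x(x+1)$. Conversely, suppose that $z=x(x+1)$ with $x\geq1$. Then $Y''$ and $Y'$ each have $x$ letters, at intervals $x$ and $x+1$ respectively. We give $C$ the letter $a$ at the times $jx$ and the letter $b$ at the times $j(x+1)+1$, for $0\leq j<x$. These letters alternate, and we have a timed solution.

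\section{The undecidability theorem}\label{state}

\subsection{}\label{product}
Let $\Sigma$ be the simplicial complex with vertices $1,\dots,5$ and triangles $123$, $134$, $235$. Put
\[
\sE=\{12,14,23,34,25,35,33\}.
\]
We regard the elements of $\sE$ as edges of $\Sigma$, the last being reduced to the vertex $3$.

Let $\cE$ be a system. An {\em occurrence} is a place occupied by an unknown in an equation; thus an equation has two or three occurrences. We write $\Gamma_o$ for the graph of the unknown at the occurrence $o$. Let $\oG$ be the direct product of the following groups, whose projections we name as indicated.

One copy of $A$, with projection $\epsilon$.

For $1\leq i\leq5$ and each non-zero $\lambda\in\mF_\ell^t$, a copy of $Q'$, with projection $\sigma_{i,\lambda}$.

For each $e\in\sE$, a copy of $Q'^{\,t}$, with projection $\tau_e$.

For each occurrence $o$, three copies of $Q^t$, with projections $\kappa^o_0,\kappa^o_1,\kappa^o_2$.

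For each occurrence $o$ and each vertex $u$ of $\Gamma_o$, two copies of $Q^t$, with projections $\sS^o_u$ and $\sB^o_u$.

\noindent The group $\oG$ has no element of order $\ell^2$. For a basis $\fb$ of $\mF_\ell^t$, we put $\sigma_{i,\fb}=(\sigma_{i,\lambda})_{\lambda\in\fb}$, and regard it as a single switch. We call {\em cable} any of the families $\sS^o=(\sS^o_u)_u$ and $\sB^o=(\sB^o_u)_u$. For a cable $\sC$ and a set $\Phi$ of vertices, we put $\sC_\Phi=\{\sC_u\mid u\in\Phi\}$.

\subsection{}\label{list}
We consider the following clauses for $\oG$, for all possible values of the indices.

\smallskip
(C1)\ $(\sigma_{i,\fb},\tau_e\,|\,\emptyset)$, where $i$ is an end of $e$.

\smallskip
(C2)\ For a cable $\sC$, the clause $(\{\sC_u\}_u\,|\,\emptyset)$, and the clauses $(\emptyset\,|\,\sC_\Phi)$ where $\Phi$ is not a simplex.

\smallskip
(C3)\ $(\emptyset\,|\,\tau_{33},\sC_u)$, where $\sC$ is a cable and $u$ is not the terminus; and $(\emptyset\,|\,\tau_{12},\sS^o_u)$, where $u$ is not the origin.

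\smallskip
(C4)\ $(\kappa^o_1\,|\,\tau_{12})$ and $(\kappa^o_2\,|\,\tau_{14})$; and $(\emptyset\,|\,\kappa^o_0,\sB^o_u)$, where $u$ is not the origin.

\smallskip
(C5)\ $(\sB^o_u\,|\,\tau_{23},\sS^o_u)$; and $(\sB^o_u\,|\,\tau_{34},\sB^{o'}_u)$, where $o$ and $o'$ are distinct occurrences of the same unknown.

\smallskip
(C6)\ For an equation $\alpha(U)=V$, with occurrences $o,o'$ of $U,V$, the clauses $(\emptyset\,|\,\sS^o_\Phi,\sS^{o'}_{\Phi'})$ where $\alpha(\Phi)\cup\Phi'$ is not a simplex.

\smallskip
(C7)\ For an equation $W=UV$, with occurrences $o,o',o''$ of $W,U,V$, the clauses
\[
(\emptyset\,|\,\tau_{25},\sS^o_\Phi,\sS^{o'}_{\Phi'}),\qquad
(\emptyset\,|\,\tau_{35},\sS^o_\Phi,\sS^{o''}_{\Phi'}),
\]
where $\Phi\cup\Phi'$ is not a simplex, and the clauses
\[
(\emptyset\,|\,\tau_{35},\sS^{o'}_u),\qquad(\emptyset\,|\,\tau_{25},\sS^{o''}_u),\qquad
(\emptyset\,|\,\tau_{25},\tau_{35},\sS^o_u),
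\]
where $u$ is not the origin.

\smallskip\noindent
In each of them the second member has at most $11<\ell$ elements.

\subsection{}\label{group}
For each subgroup $D\simeq\mF_\ell^2$ of $\oG$ that violates one of these clauses, let $\oG_D$ be the extension of $\oG$ by $\Coind_D^{\oG}\mF_\ell$ with class $e_D$ \eqref{class}. For each occurrence $o$, let $\oG_o=\oG\times_{G_0}\Pi$, where $\oG\rightarrow G_0$ is $(\epsilon,\kappa^o_0,\kappa^o_1,\kappa^o_2)$. We denote by $G(\cE)$ the fibre product over $\oG$ of all the groups $\oG_D$ and $\oG_o$. By construction, $G(\cE)\rightarrow\oG$ imposes the clauses \ref{list} in degree $2$.

A subgroup of $G(\cE)$ is called {\em full} if it maps onto $A$ by $\epsilon$, and onto the quotient $\mZ/p$ of $Q'$ by each $\sigma_{i,\lambda}$.

\begin{teo}\label{nec}
If a full subgroup of $G(\cE)$ belongs to $\pi_A(X)$, then $\cE$ has a solution.
\end{teo}

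The proof is given in Section \ref{Pnec}.

\begin{teo}\label{suf}
If $\cE$ has a timed solution, then some full subgroup of $G(\cE)$ belongs to $\pi_A(X)$.
\end{teo}

The proof is given in Section \ref{Psuf}.

\begin{teo}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $n\geq t\geq26$. There is no algorithm which decides, from the multiplication table of a finite group, whether it is the Galois group of a connected finite \'etale cover of $\Spec k[[x_1,\dots,x_n]][1/x_1\cdots x_t]$.
\end{teo}

The groups $Q$, $Q'$ and the homomorphism $\Pi\rightarrow G_0$ are finite data independent of $\cE$. Starting from them, the construction of $G(\cE)$ involves only finite groups and cocycles on finite groups. So the finite list of full subgroups of $G(\cE)$ can be computed from $\cE$. By \ref{dioph}, \ref{nec} and \ref{suf}, a polynomial $P$ has an integer zero if and only if a full subgroup of $G(\cE_P)$ belongs to $\pi_A(X)$. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, no algorithm decides whether a polynomial with integer coefficients has an integer zero.

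\section{Proof of Theorem \ref{nec}}\label{Pnec}

\subsection{}\label{states}
Let $\varphi\colon\pi_1(X)\rightarrow G(\cE)$ have full image. For $\prec$ in $\fO$, restrict $\rho_\prec$ to the first $t$ factors of $\Lambda$ and compose with the projection to $\oG$. We obtain $s_\prec\colon\mF_\ell^t\rightarrow\oG$. The $t$ components of $\epsilon\circ\varphi$ form a basis of $\rH^1(X,\mF_\ell)$, as do the $[x_i]$. So $\epsilon\circ s_\prec$ is bijective.

For a switch $S$, let $d_\prec(S)$ be the codimension of $\ker(S\circ s_\prec)$. By \ref{rank}, the inequality \eqref{ineq} holds with $m=2$ for every clause of \ref{list}. Applying the same lemma to $\Pi\rightarrow G_0$, we get
\begin{equation}\label{three}
d_\prec(\kappa^o_j)\leq d_\prec(\kappa^o_0)+2\qquad(j=1,2).
\end{equation}

\subsection{}\label{points}
Fix a vertex $i$ of $\Sigma$. For each non-zero $\lambda\in\mF_\ell^t$, Proposition \ref{convex}(i), applied to $\sigma_{i,\lambda}\circ\varphi$, provides an exponent with a negative coordinate of some index $j(\lambda)\leq t$. Since $t<\ell$, some fibre of $\lambda\mapsto j(\lambda)$ contains a basis $\fb$. If the corresponding coordinate of $w\in\mR_{>0}^n$ is large enough compared with the others, then $d_\prec(\sigma_{i,\fb})=0$ for all $\prec$ refining $w$. So this holds on a non-empty open set of vectors $w$.

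We choose a point $w_i$ in this open set, for each $i$, in such a way that the $5n$ coordinates of $w_1,\dots,w_5$ are algebraically independent over $\mQ$. Let $\xi\mapsto w(\xi)$ be the map $\Sigma\rightarrow\mR_{>0}^n$ which is affine on simplices and sends $i$ to $w_i$. We have $M_{w_i}=0$. For every $\xi$, the group $M_{w(\xi)}$ has rank at most $2$. Indeed, three independent elements of it would give a singular $3\times3$ matrix when paired with the vertices of a triangle containing $\xi$. This contradicts algebraic independence.

We say that $\prec$ is {\em above} $\xi$ if it refines $w(\xi)$. The pairs $(\xi,\prec)$ with this property form a closed subset of $\Sigma\times\fO$, on which the functions $d_\prec(S)$ are locally constant by \ref{cont}(i). The group $\Lambda_{w(\xi)}\cap\mZ_\ell^t$ is a direct summand of $\mZ_\ell^t$ of corank at most $2$. So by \ref{cont}(ii),
\begin{equation}\label{jump}
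|d_\prec(S)-d_{\prec'}(S)|\leq2\qquad\text{if $\prec$ and $\prec'$ are above the same point}.
\end{equation}

\begin{lem}\label{edges}
If $\prec$ is above a point of $e\in\sE$, then $d_\prec(\tau_e)\geq t-2$.
\end{lem}

By (C1) and the choice of the $w_i$, we have $d_\prec(\tau_e)\geq t-1$ at the ends of $e$. The homomorphism $\tau_e\circ s_\prec$ takes its values in $\mF_\ell^t\subset Q'^{\,t}$, so it is given by $t$ linear forms. At each end, at most one of them is zero. By \ref{convex}(ii), those which are non-zero at both ends have constant kernels along $e$. They span a space of dimension at least $t-2$.

\subsection{}\label{maps}
Let $\sC$ be a cable with graph $\Gamma$. For $\prec$ in $\fO$, put
\[
\Delta_\prec(\sC)=\{u\mid d_\prec(\sC_u)\geq2\}.
\]
By (C2), this is a simplex of $\Gamma$. For a vertex $u$, let $\Sigma_u$ be the set of $\xi\in\Sigma$ such that $d_\prec(\sC_u)\geq3$ for all $\prec$ above $\xi$. Its complement is the image of a compact set, so it is open.

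These sets cover $\Sigma$. Indeed, let $\prec$ be above $\xi$. By (C2), $\sum_ud_\prec(\sC_u)\geq t-1\geq25$. As $\Gamma$ has at most six vertices, $d_\prec(\sC_u)\geq5$ for some $u$, and then $\xi\in\Sigma_u$ by \eqref{jump}.

A partition of unity subordinate to this covering gives the barycentric coordinates of a continuous map $f_\sC\colon\Sigma\rightarrow\Gamma$. For every $\prec$ above $\xi$, the point $f_\sC(\xi)$ lies in the simplex $\Delta_\prec(\sC)$. We write $f_o$ and $g_o$ for the maps associated with $\sS^o$ and $\sB^o$.

\begin{lem}\label{transport}
The restriction of $f_o$ to the edge from $2$ to $3$ is a path from the origin to the terminus of $\Gamma_o$. Its homotopy class depends only on the unknown of which $o$ is an occurrence.
\end{lem}

By (C3) and \ref{edges}, both $f_o(3)$ and $g_o(3)$ are the terminus, and $f_o(2)$ is the origin. Above the edge $12$, (C4) gives $d_\prec(\kappa^o_1)\geq t-3$, hence $d_\prec(\kappa^o_0)\geq t-5$ by \eqref{three}. The last clauses of (C4) then show that $g_o$ sends this edge to the origin. The same holds for the edge $14$. Using the triangles $123$ and $134$, we see that the restrictions of $g_o$ to the edges from $2$ to $3$ and from $4$ to $3$ are homotopic with fixed ends.

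Let $\prec$ be above a point $\xi$ of the edge $23$. If $f_o(\xi)$ has a non-zero coordinate at $u$, then $d_\prec(\sS^o_u)\geq3$, and (C5) gives $d_\prec(\sB^o_u)\geq2$. So $f_o(\xi)$ and $g_o(\xi)$ both lie in $\Delta_\prec(\sB^o)$. The restrictions of $f_o$ and $g_o$ to this edge are therefore linearly homotopic, with fixed ends. In the same way, if $o$ and $o'$ are occurrences of the same unknown, $g_o$ and $g_{o'}$ are linearly homotopic on the edge $34$. The lemma follows.

\subsection{}
We assign to each unknown the class given by \ref{transport}, and check the equations. For $\alpha(U)=V$, (C6) shows that $\alpha(\Delta_\prec(\sS^o))\cup\Delta_\prec(\sS^{o'})$ is always a simplex. So $\alpha\circ f_o$ and $f_{o'}$ are linearly homotopic, and the equation holds.

For $W=UV$, the triangle $235$ allows us to compute the three classes along the path $2,5,3$. By (C7) and \ref{edges}, $f_{o'}$ is constant on the edge $35$, $f_{o''}$ is constant on the edge $25$, and the three maps $f_o,f_{o'},f_{o''}$ send $5$ to the origin. Moreover $f_o$ is linearly homotopic to $f_{o'}$ on $25$ and to $f_{o''}$ on $35$. So this equation holds too, and Theorem \ref{nec} is proved.

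\section{Proof of Theorem \ref{suf}}\label{Psuf}

\subsection{}\label{paths}
We apply Part 1 with $B_0=R$ and $\varpi=\pi$. On $\cX$ we have $v(x_i)\geq0$ and $\sum_{i\leq t}v(x_i)=1$. The integers $d$ and $K$ are those of \ref{norm}.

Take a timed solution of $\cE$. At an occurrence $o$ of $U$, let $j\mapsto U(j+j_o)$ be the translate used in \ref{timed}. Translating the timed paths, we may assume that $j_o\geq0$ for all $o$. Put $c_o=200j_o$, and choose an integer $\mu$ greater than all the $c_o+3$.

Let $c$ be a positive integer. For each unknown $U$, define a continuous path $\gamma_U\colon(-\infty,+\infty]\rightarrow\Gamma_U$ from the origin to the terminus as follows. On the interval $[d(c+200j),d(c+200j+200)]$, it is constant if $U(j)$ is blank. Otherwise it runs through the edge $U(j)$ at constant speed during the middle third, and is constant during the other two thirds. We choose $c$ so large that all the $\gamma_U$ remain at the origin up to the time $(K+4)\mu+2$.

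For an occurrence $o$ of $U$, put $\gamma_o(r)=\gamma_U(r+dc_o)$. For an equation $\alpha(U)=V$, we have $\alpha\circ\gamma_o=\gamma_{o'}$. For an equation $W=UV$, with the notation of (C7), we have
\begin{equation}\label{cut}
\begin{aligned}
&\gamma_o(r)=\gamma_{o'}(r)\ \text{ and $\gamma_{o''}(r)$ is the origin}&&\text{for }r\leq d(c+60),\\
&\gamma_o(r)=\gamma_{o''}(r)\ \text{ and $\gamma_{o'}(r)$ is the origin}&&\text{for }r\geq d(c-60).
\end{aligned}
\end{equation}

For a vertex $u$ of $\Gamma_U$ and $r\in\mZ$, put $\beta_{U,u}(r)=1$ if the barycentric coordinate of $\gamma_U(r)$ at $u$ is $>1/4$, and $\beta_{U,u}(r)=0$ otherwise. Choose $N\geq0$ such that the polynomials \eqref{poly} associated with all the $\beta_{U,u}$ have their coefficients in $\pi^{-N}R$. Finally, choose an integer $L>c$ such that $L-3>(\nu+1)N$, with $\nu$ as in \ref{close}, and such that all the $\gamma_U$ remain at the terminus from the time $L-5$ on.

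\subsection{}\label{torsor}
Put
\[
z=(x_3x_4)^Lx_5^c,\qquad\eta=(x_2x_3)^L,\qquad z_o=\pi^{c_o}z .
\]
For each occurrence $o$, the substitution
\begin{equation}\label{subst}
y\mapsto\pi^{\mu-1},\qquad Z_1\mapsto z_o,\qquad Z_2\mapsto\eta
\end{equation}
defines a continuous homomorphism from the Tate ring of \ref{norm} to $R[1/\pi]$. It sends the element $x_1\cdots x_ty$ to $\pi^\mu$. Let $H_o\in R$ be the image of $H$. For occurrences $o,o'$, we have
\begin{equation}\label{cong}
H_o\in(z,\eta)R,\qquad H_o-z_o^d\in\eta R,\qquad H_o-H_{o'}\in zR .
\end{equation}

We associate with the elements of $\sE$ the monomials
\begin{gather*}
m_{12}=\pi/z,\qquad m_{14}=\pi/\eta,\qquad m_{23}=\eta/\pi^{L-1},\qquad m_{34}=z/\pi^{L-1},\\
m_{25}=\pi^{c+1}/z,\qquad m_{35}=z/\pi^{c-1},\qquad m_{33}=x_3^L/\pi^{L-1}.
\end{gather*}
The function $v(m_e)$ is an affine function of the point $(v(x_1),\dots,v(x_t))$ of the standard simplex. If $i$ is an end of $e$, its value at the $i$-th vertex is at least $1$. So we can choose an integer $L'\geq1$ such that $v(m_e)>0$ wherever $v(x_i)\geq1-1/L'$ for an end $i$ of $e$. Put $m_i=\pi^{L'-1}/x_i^{L'}$.

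We define a $\oG$-torsor $\cY$ on $X$ by its components. Its component at $\epsilon$ is $\cK$. Its components at $\sigma_{i,\lambda}$ and $\tau_e$ are $\cQ'_\lambda(m_i)$ and $\cQ'(m_e)$. Its components at $\kappa^o_0,\kappa^o_1,\kappa^o_2$ are the inverse images by \eqref{subst} of those of $\cY_0$. For an occurrence $o$ of $U$, its components at $\sS^o_u$ and $\sB^o_u$ are
\[
\cQ(\beta_{U,u},z_o^d)\qquad\text{and}\qquad\cQ(\beta_{U,u},H_o).
\]
We say that a switch is on or off when the corresponding torsor is.

\begin{prop}\label{two}
The torsor $\cY$ satisfies every clause of \ref{list} in two colours.
\end{prop}

We use \ref{qprime} and \ref{step2} throughout.

\smallskip
(C1) The sets $\{v(m_i)>0\}$ and $\{v(m_e)>0\}$ cover $\cX$, by the choice of $L'$. The switch $\sigma_{i,\fb}$ is on over the first, and $\tau_e$ is on over the second.

\smallskip
(C2) Let $\sC$ be $\sS^o$ or $\sB^o$, where $o$ is an occurrence of $U$, and let $h$ be $z_o^d$ or $H_o$ accordingly. Cover $\cX$ by the sets $\Omega_r=\{|v(h)-r|<1\}$, for integers $r<L$, and $\Omega_L=\{v(h)>L-1\}$. Those of even index are disjoint, as are those of odd index. The barycentric coordinates of $\gamma_U$ vary by less than $1/4$ on any interval of length $3$. Hence $\sC_u$ is on over $\Omega_r$ if the coordinate of $\gamma_U(r)$ at $u$ is at least $1/2$, and off if this coordinate is zero. Some coordinate is at least $1/2$, and the non-zero coordinates form a simplex. So the clauses (C2) are satisfied over each $\Omega_r$.

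\smallskip
(C3) The switch $\tau_{33}$ is off over $\{Lv(x_3)<L-2\}$. Over $\{Lv(x_3)>L-3\}$, both $v(z_o^d)$ and $v(H_o)$ exceed $L-3$, by \eqref{cong}. So $\sC_u$ is off there unless $u$ is the terminus. The switch $\tau_{12}$ is off over $\{v(z)>2\}$. Over $\{v(z)<3\}$ we have $v(z_o^d)<d\mu<K\mu$, so $\sS^o_u$ is off there unless $u$ is the origin.

\smallskip
(C4) By \ref{norm}, $\kappa^o_1$ is on over $\{v(z_o)<\mu\}$, which contains $\{v(z)<3\}$, while $\tau_{12}$ is off over $\{v(z)>2\}$. The second clause is treated in the same way, with $\eta$ in place of $z$. For the last ones, $\kappa^o_0$ is off over $\{v(H_o)>(K+3)\mu\}$. By the choice of $c$, $\sB^o_u$ is off over $\{v(H_o)<(K+4)\mu\}$ unless $u$ is the origin.

\smallskip
(C5) Let $F$ be one of the polynomials \eqref{poly} associated with $\beta_{U,u}$. For $h,h'\in R$, we have $v(F(h))\geq-N$ and $v(F(h)-F(h'))\geq v(h-h')-N$. By \ref{close} and the choice of $L$, the torsors $\cQ(\beta_{U,u},h)$ and $\cQ(\beta_{U,u},h')$ are isomorphic over $\{v(h-h')>L-3\}$. By \eqref{cong}, the components at $\sB^o_u$ and $\sS^o_u$ are thus isomorphic over $\{v(\eta)>L-3\}$, while $\tau_{23}$ is off over $\{v(\eta)<L-2\}$. Likewise the components at $\sB^o_u$ and $\sB^{o'}_u$ are isomorphic over $\{v(z)>L-3\}$, while $\tau_{34}$ is off over $\{v(z)<L-2\}$.

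\smallskip
(C6) Cover $\cX$ by the sets $\Omega'_r=\{|v(z^d)-r|<1\}$, for $r\in\mZ$, coloured by the parity of $r$. Since $v(z_o^d)=v(z^d)+dc_o$, the switch $\sS^o_u$ is off over $\Omega'_r$ whenever the coordinate of $\gamma_o(r)$ at $u$ is zero. Suppose that no switch of $\sS^o_\Phi\cup\sS^{o'}_{\Phi'}$ is off over $\Omega'_r$. Since $\alpha(\gamma_o(r))=\gamma_{o'}(r)$, the set $\alpha(\Phi)\cup\Phi'$ is contained in the support of $\gamma_{o'}(r)$, so it is a simplex. Hence the clauses (C6) are satisfied over each $\Omega'_r$.

\smallskip
(C7) We use the same covering. Over $\Omega'_r$, the switch $\tau_{25}$ is off if $r>d(c+60)$, and $\tau_{35}$ is off if $r<d(c-60)$. For each clause, the remaining values of $r$ are dealt with by \eqref{cut}, as for (C6).

\subsection{}
We can now conclude. Choose a homomorphism $\overline{\varphi}\colon\pi_1(X)\rightarrow\oG$ defining $\cY$. For each $o$, Proposition \ref{Pi} and the substitution \eqref{subst} give a homomorphism $\pi_1(X)\rightarrow\Pi$ whose composite to $G_0$ is conjugate to $(\epsilon,\kappa^o_0,\kappa^o_1,\kappa^o_2)\circ\overline{\varphi}$. The group $A$ is abelian, and the other factors concerned are distinct for distinct $o$. So, after conjugating $\overline{\varphi}$, we may assume that it lifts to every $\oG_o$. By \ref{two} and \ref{vanish}, it also lifts to every $\oG_D$. It therefore lifts to a homomorphism $\varphi\colon\pi_1(X)\rightarrow G(\cE)$.

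The image of $\varphi$ maps onto $A$, since $\cK$ is connected. The $\mZ/p$-torsor induced by $\sigma_{i,\lambda}\circ\varphi$ is the Artin--Schreier torsor of the monomial $x^\lambda m_i^\ell$, in which $x_i$ has the negative exponent $\lambda_i-\ell$. After extracting $p$-th roots as in the proof of \ref{convex}, we see that this torsor is ramified at some $v_\prec$, and hence non-trivial. So the image of $\varphi$ is full, and Theorem \ref{suf} is proved.

\begin{thebibliography}{99}

\bibitem{as1} A. Abbes, T. Saito, {\em Ramification of local fields with imperfect residue fields}, Amer. J. Math. {\bf 124} (2002), 879--920.

\bibitem{as2} A. Abbes, T. Saito, {\em Analyse micro-locale $\ell$-adique en caract\'eristique $p>0$: le cas d'un trait}, Publ. RIMS {\bf 45} (2009), 25--74.

\bibitem{ab1} S. S. Abhyankar, {\em On the ramification of algebraic functions}, Amer. J. Math. {\bf 77} (1955), 575--592.

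\bibitem{ab2} S. S. Abhyankar, {\em Local fundamental groups of algebraic varieties}, Proc. Amer. Math. Soc. {\bf 125} (1997), 1635--1641.

\bibitem{ach} P. Achinger, {\em Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. {\bf 210} (2017), 453--499; numbering as in arXiv:1701.03197.

\bibitem{bs} J. R. B\"uchi, S. Senger, {\em Definability in the existential theory of concatenation and undecidable extensions of this theory}, Z. Math. Logik Grundlag. Math. {\bf 34} (1988), 337--342.

\bibitem{cg} L. Ciobanu, A. Garreta, {\em Group equations with abelian predicates}, arXiv:2204.13946.

\bibitem{ep} A. J. Engler, A. Prestel, {\em Valued fields}, Springer, 2005.

\bibitem{gk} E. Gafni, E. Koutsoupias, {\em Three-processor tasks are undecidable}, SIAM J. Comput. {\bf 28} (1999), 970--983.

\bibitem{sga1} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

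\bibitem{har} D. Harbater, {\em Abhyankar's conjecture on Galois groups over curves}, Invent. Math. {\bf 117} (1994), 1--25.

\bibitem{hops} D. Harbater, A. Obus, R. Pries, K. Stevenson, {\em Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. {\bf 55} (2018), 239--287.

\bibitem{hp} D. Harbater, M. van der Put, {\em Valued fields and covers in characteristic $p$}, with an appendix by R. Guralnick, in Valuation theory and its applications I, Fields Inst. Commun. {\bf 32} (2002), 175--204.

\bibitem{hs} D. Harbater, K. F. Stevenson, {\em Abhyankar's local conjecture on fundamental groups}, in Algebra, arithmetic and geometry with applications, Springer, 2004, 473--485.

\bibitem{hub} R. Huber, {\em \'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Math. {\bf E30}, Vieweg, 1996.

\bibitem{mat} Yu. V. Matiyasevich, {\em The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR {\bf 191} (1970), 279--282.

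\bibitem{ray} M. Raynaud, {\em Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar}, Invent. Math. {\bf 116} (1994), 425--462.

\end{thebibliography}

\end{document}
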